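# CFL Reachability Is No Harder Than Online Matrix–Vector Multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve all-pairs context-free language (CFL) reachability and Andersen's pointer analysis deterministically in time $n^3/2^{\Omega(\sqrt{\log n})}$. Earlier algorithms improve on cubic time only by polylogarithmic factors. We also reduce both problems to online Boolean matrix–vector multiplication (OMv). Under edge insertions, reachability for every grammar that generates a word of length at least two is subcubic-equivalent to OMv. Finally, we solve all-pairs Dyck-1 reachability in $\tilde O(mn)$ time. This settles its complexity on sparse graphs, which Koutris and Deep left open.

## 1. Introduction

Fix a context-free grammar. In *all-pairs CFL reachability* the input is an edge-labelled digraph with $n$ vertices and $m\ge n/2$ edges. The output is the set of pairs joined by a walk whose label the grammar generates. A grammar is *join-inducing* if it generates a word of length at least two.

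### 1.1 Previous results

Koutris and Deep [KD23] prove two main results.

- **A dichotomy.** A join-inducing grammar can be handled in time $O(n^3)$, and needs time $n^{3-o(1)}$ for combinatorial algorithms under the combinatorial Boolean matrix multiplication hypothesis. Every other grammar takes linear time.
- **Sparse graphs.** Dyck-$k$ reachability for $k\ge2$ and Andersen's analysis take time $O(m^3)$. They need time $m^{3-o(1)}$ for combinatorial algorithms under the combinatorial clique hypothesis. For Dyck-1, they ask whether the exponent of $m$ is 2, 3, or in between.

To our knowledge, the best previous bounds are as follows.

*General grammars.* The cubic bound [AHU68, Yan90] was improved to $O(n^3/\log n)$ by Rytter [Ryt85] and Chaudhuri [Cha08]. Majumdar [Maj26] recently obtained $O(n^3(\log\log n)^2/\log^2 n)$. See [BM26] for a current account.

*Relation to OMv.* In OMv we are given an $n\times n$ Boolean matrix $M$ and then $n$ vectors. Each Boolean product $Mv$ must be output before the next vector arrives. The OMv hypothesis [HKNS15] says that no randomized algorithm does this in total time $O(n^{3-\varepsilon})$. The best bound is $n^3/2^{\Omega(\sqrt{\log n})}$, by a randomized algorithm of Larsen and Williams [LW17]. Bringmann, Grønlund, Künnemann and Larsen [BGKL24] reduce NFA acceptance both to OMv and to CFL reachability. We know of no earlier reduction from CFL reachability to OMv.

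*Dyck-1.* For the grammar $S\to\varepsilon\mid SS\mid(S)$, the best bound is $\tilde O(n^\omega)$, where $\omega$ is the matrix multiplication exponent [Bra18, MP21].

### 1.2 New results

A *binary program* is a fixed Datalog program whose rules have the forms

$$A(u,v)\leftarrow B(u,w),C(w,v),\qquad A(u,v)\leftarrow B(u,v),\qquad A(u,v)\leftarrow B(v,u).$$

Splitting long rules turns every CFL reachability problem into a binary program; the identity relation represents the empty word. The same holds for Andersen's analysis on $n$ variables. Its rules are $T\leftarrow\alpha\mid Te\mid TT\beta\mid T\gamma\bar T$, where $\bar T$ is the transpose of $T$ [KD23, §6].

In *incremental* evaluation the domain $[n]$ is fixed and distinct input facts arrive one at a time. After each arrival we must report all newly derivable facts. Static evaluation is a special case.

**Theorem 1.** Every binary program can be evaluated incrementally and deterministically in total time $n^3/2^{\Omega(\sqrt{\log n})}$. In particular, this bound holds for all-pairs CFL reachability and for Andersen's analysis.

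This improves the cubic upper bounds above, in terms of both $n$ and $m$, by more than any polylogarithmic factor. The bound also holds for incremental transitive closure. By the standard reduction (see [CMS22]), it holds for every language of a two-way nondeterministic pushdown automaton. A saving of $2^{\omega(\sqrt{\log n})}$, even for the static problem, would improve the best known bound for NFA acceptance [BGKL24].

**Theorem 2.**

(a) If OMv can be solved in time $O(n^{3-\varepsilon})$, then every binary program can be evaluated incrementally in total time $O(n^{3-\Omega(\varepsilon^2)})$, with high probability.

(b) If incremental all-pairs reachability for some join-inducing grammar takes total time $O(n^{3-\varepsilon})$, then so does OMv.

Thus, in the incremental setting, all join-inducing grammars are subcubic-equivalent to each other and to OMv, with no restriction to combinatorial algorithms. Part (a) also shows that cubic hardness of static CFL reachability, or of Andersen's analysis, implies the OMv hypothesis. Part (b) is a routine adaptation of known reductions.

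**Theorem 3.** All-pairs Dyck-1 reachability can be solved in expected time $\tilde O(mn)$, without matrix multiplication. Every reported pair is correct, and with high probability all reachable pairs are reported.

The output can contain $\Omega(m^2)$ pairs [KD23, §4.4]. So the exponent of $m$ for all-pairs Dyck-1 is exactly 2, unconditionally. This completes the sparse classification of Dyck-$k$ in [KD23], and shows that the restriction $k\ge2$ in their cubic lower bound is necessary. It also matches their conditional $m^{2-o(1)}$ lower bound for a single pair.

Theorem 1 is not truly subcubic. It uses fast rectangular matrix multiplication, and we claim no space bound better than its time bound.

### 1.3 Ideas and credit

An OMv algorithm does not directly speed up CFL reachability. Facts may be derived one at a time, in up to $\Theta(n^2)$ dependent steps, and both factors of each product change. We freeze the changing sets into batches and snapshots. For each batch and each output row, we list the elements still missing from that row at most once, when there are few of them.

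Section 4 adapts the library of sparse rectangles from [LW17]. It also uses the small-bias polynomial method of Chan and Williams [CW16], which builds on [AWY15]. Section 5 computes maximal matchings with OMv, an idea used by Liu [Liu24]. Section 6 extends hub sampling [UY91] to counter configurations.

We use a word RAM with $O(\log n)$-bit words, and $\tilde O$ hides factors polylogarithmic in $n$. In Sections 2–5 we pad $n$ to a sufficiently large power of two.

## 2. The absorption problem

The *absorption problem* is to maintain sets $Z_w,X_u\subseteq[n]$, for $w,u\in[n]$, under two online operations. All sets start empty.

- $\mathrm{grow}(w,v)$ adds $v$ to $Z_w$.
- $\mathrm{absorb}(u,w)$ replaces $X_u$ by $X_u\cup Z_w$ and reports the new elements of $X_u$ in increasing order.

Each operation occurs at most once with each pair of arguments.

**Lemma 4.** Incremental evaluation of a binary program reduces to $O(1)$ instances of the absorption problem and $O(n^2)$ additional time.

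*Proof.* Keep a table of known facts and a queue of unprocessed facts. Each fact is queued once, and the queue is emptied after each input. Copy and transpose rules take constant time per fact.

For a rule $A(u,v)\leftarrow B(u,w),C(w,v)$ use two instances.

- In the first, processing $C(w,v)$ calls $\mathrm{grow}(w,v)$. Processing $B(u,w)$ calls $\mathrm{absorb}(u,w)$ and derives $A(u,v)$ for each reported $v$.
- In the second, processing $B(u,w)$ calls $\mathrm{grow}(w,u)$. Processing $C(w,v)$ calls $\mathrm{absorb}(v,w)$ and derives $A(u,v)$ for each reported $u$.

Each fact makes its grow calls before its absorb calls.

Every derived fact is valid. Conversely, suppose $B(u,w)$ and $C(w,v)$ have both been processed. If $C(w,v)$ was processed no later than $B(u,w)$, then $v\in X_u$ in the first instance, so $A(u,v)$ has been derived. Otherwise the second instance derives it. ∎

## 3. A framework for absorption

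### 3.1 Estimating intersection sizes

**Lemma 5.** Suppose at most $N$ sets $F_1,F_2,\ldots\subseteq[n]$ arrive online, where $N\ge n$. A deterministic algorithm can output, when $F_j$ arrives, estimates of $|F_i\cap F_j|$ for all $i<j$. Its total time and the sum of all absolute errors are both $O(N^2n^{0.99})$.

*Proof.* Let $q$ be the largest power of two with $q\le n^{0.01}$, and let $d=q^6$. We first show how to sparsify a $d\times d$ zero-one matrix $M$.

Take 4-wise independent bits $\xi_{ij}$ with $\Pr[\xi_{ij}=1]=1/q$. Polynomials of degree at most three over $\mathbb F_{d^2}$ give such a sample space of size $d^8$. Put $M'_{ij}=q\xi_{ij}M_{ij}$ and $E=M-M'$. Each entry of $E$ has mean zero, second moment at most $q$, and fourth moment at most $q^3$. In

$$\operatorname{tr}\big((EE^{\mathsf T})^2\big)=\sum_{i,i',j,j'}E_{ij}E_{i'j}E_{i'j'}E_{ij'},$$

the terms with $i\ne i'$ and $j\ne j'$ have mean zero. The expected trace is therefore at most $2d^3q^2+d^2q^3\le3d^4/q^4$.

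By Markov's inequality, at some sample point $M'$ has at most $3d^2/q$ nonzero entries and the trace is at most $9d^4/q^4$. Exhaustive search finds such a point in time $O(d^{12})$. The spectral norm of $E$ is then at most $\sqrt3\,d/q$. Hence, for all $x\in\{0,1\}^d$,

$$\|Mx-M'x\|_1\le d\,\|E\|\le\sqrt3\,d^2/q.$$

Now store the arriving sets as rows of a matrix. Whenever $d$ further rows have arrived, cut them into $d\times d$ tiles and sparsify each tile. This costs $O(Nnd^{10})=O(Nn^{1.6})$ in total.

To process a new set, multiply its indicator vector by the sparsified tiles, and treat the fewer than $d$ remaining rows exactly. This takes time $O(Nn/q+dn)$ and has total error $O(Nn/q)$. Sum over all arrivals. ∎

### 3.2 Batches, snapshots and lists

Let $s$ and $t$ be powers of two satisfying

$$s^2\le t,\qquad t^3s\le n^{0.01},\tag{1}$$

and put $\theta=n/t$.

**Batches.** Split each $Z_w$, in order of insertion, into *batches* of exactly $n/s$ elements and a smaller *buffer*. A batch never changes once created. There are at most $ns$ batches, and so at most $n^2s$ pairs $(F,u)$ with $F$ a batch and $u\in[n]$.

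**Snapshots.** A *snapshot* of $u$ is a copy of $[n]\setminus X_u$. We take one initially and one immediately after every $\theta$-th insertion into $X_u$, even in the middle of an operation. The current snapshot $T_u$ satisfies

$$[n]\setminus X_u\subseteq T_u,\qquad |T_u\cap X_u|<\theta.\tag{2}$$

**Lists.** To *list* a pair $(F,u)$ is to compute and store $F\cap T_u$. The stored list contains $F\setminus X_u$ at all later times. Each pair is listed at most once.

**Absorbing.** To execute $\mathrm{absorb}(u,w)$, first scan the buffer of $Z_w$. Then, for each batch $F$ of $Z_w$, scan the list of $(F,u)$ if there is one. Otherwise scan $F$ itself; we call this a *full scan*. Insert every scanned element that is missing from $X_u$. This is correct whichever pairs are listed, and each pair is scanned at most once.

**Candidates.** An *event* is the creation of a batch or a snapshot. There are at most $N=3nt$ events. We feed all the created sets to Lemma 5. The *candidates* of an event are the unlisted pairs $(F,u)$ such that

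- the newly created set is $F$ or $T_u$, and
- the estimate of $|F\cap T_u|$ is at most $2.5\theta$.

At each event a *listing procedure* lists some or all of the candidates. Sections 4 and 5 give two such procedures.

Consider a full scan of $(F,u)$, and let $T_u$ be the snapshot that is current when the scan starts. Call the scan *deferred* if $(F,u)$ was a candidate at the event that created the later of $F$ and $T_u$.

**Lemma 6.** Apart from the listing procedure and the deferred scans, the total time is $O(n^3/s)$.

*Proof.* Call an estimate *wrong* if its error exceeds $\theta/2$. By Lemma 5 and (1), the number $W$ of wrong estimates satisfies

$$W=O(N^2n^{0.99}/\theta)=O(n^{1.99}t^3)=O(n^2/s).\tag{3}$$

Estimation and bookkeeping cost $O(N^2n^{0.99})=O(n^3/s)$. Buffer scans cost $O(n^2\cdot n/s)$.

A list has length at most $3\theta$ unless its estimate was wrong. So list scans cost $O(n^2s\,\theta+Wn)=O(n^3/s)$.

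In a full scan that is not deferred, the estimate of $|F\cap T_u|$ exceeds $2.5\theta$. At most $W$ such scans have a wrong estimate. In each of the others $|F\cap T_u|>2\theta$, so by (2) the scan adds more than $\theta$ elements to $X_u$. That happens at most $t$ times for each $u$. These full scans therefore cost $O((W+nt)\,n/s)=O(n^3/s)$. ∎

## 4. Proof of Theorem 1

Let $s=2^{\lfloor\delta\sqrt{\log n}\rfloor}$ for a sufficiently small absolute constant $\delta>0$, and let $t=s^8$. Then (1) holds for large $n$. Put $R=3s^{21}$. Partition $[n]$ into *blocks* of $g=s^2$ consecutive elements.

We use two published results.

- **Small-bias sets** [AGHP92]. In time $\operatorname{poly}(R/\eta)$ one can construct a multiset $\mathcal B\subseteq\{0,1\}^R$ of size $O(R^2/\eta^2)$ such that $\big|\sum_{r\in\mathcal B}(-1)^{r\cdot y}\big|\le\eta|\mathcal B|$ for every nonzero $y\in\{0,1\}^R$.
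- **Rectangular multiplication** ([Cop82]; see [Wil14]). A $d\times d^{0.1}$ matrix and a $d^{0.1}\times d$ matrix, over a prime field of size $\operatorname{poly}(d)$, can be multiplied deterministically in time $d^2\operatorname{polylog}d$.

**Lemma 7.** Let $T,T_1,\dots,T_R\subseteq[n]$ and $\sigma_1,\dots,\sigma_k\subseteq[R]$ be given. In time $\tilde O((k+\sqrt n)\,n/g)$ we can decide, for every $j\le k$ and every block $J$, whether $J$ meets $T\setminus\bigcup_{i\in\sigma_j}T_i$.

*Proof.* Take $\mathcal B$ with $\eta=1/(4g)$, and let $\phi(y)=\sum_{r\in\mathcal B}(-1)^{r\cdot y}$. Define $y^{j,v}\in\{0,1\}^R$ by setting $y^{j,v}_i=1$ exactly when $i\in\sigma_j$ and $v\in T_i$. We must decide whether $y^{j,v}=0$ for some $v\in T\cap J$. Put

$$\Sigma(j,J)=\sum_{v\in T\cap J}\phi(y^{j,v}).$$

This sum is at least $\frac34|\mathcal B|$ if such a $v$ exists, and at most $\frac14|\mathcal B|$ otherwise. Its absolute value is at most $g|\mathcal B|$. It therefore suffices to compute it modulo the least power $2^\ell>2g|\mathcal B|$. Note that $\ell=O(\log s)$.

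Since $(-1)^{r\cdot y}=\prod_i(1-2r_iy_i)$, we have

$$\phi(y)\equiv\sum_{I\subseteq[R],\ |I|<\ell}c_I\prod_{i\in I}y_i\pmod{2^\ell},\qquad c_I=(-2)^{|I|}\sum_{r\in\mathcal B}\prod_{i\in I}r_i .$$

The number of terms is $D\le(R+1)^\ell=2^{O(\log^2s)}$. For small enough $\delta$ this is at most $n^{0.05}$. Substituting gives

$$\Sigma(j,J)\equiv\sum_{|I|<\ell}\mathbf 1[I\subseteq\sigma_j]\cdot\Big(c_I\,\Big|T\cap J\cap\bigcap_{i\in I}T_i\Big|\bmod 2^\ell\Big)\pmod{2^\ell}.$$

The right side is the product of a $k\times D$ matrix and a $D\times(n/g)$ matrix. Both can be written down in time $(k+n)\,n^{0.05+o(1)}$. The entries of the integer product are nonnegative and smaller than $D2^\ell<n$. So we may compute the product modulo a prime between $n$ and $2n$. Cut it into products with outer dimensions $\lceil\sqrt n\rceil$ and apply rectangular multiplication. ∎

**The listing procedure.** We list every candidate, so there are no deferred scans. The procedure treats batches and snapshots alike. At an event it receives a new set $T$, together with requests to compute $F\cap T$ for certain earlier sets $F$. There are at most $n^2s$ requests overall, and all but at most $W$ of them have $|F\cap T|\le3\theta$.

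We maintain a *library* $T_1,T_2,\ldots$ of earlier sets. Each created set $F$ has a *signature* $\sigma(F)$, which is an initially empty set of library indices. We store

$$\hat F=[n]\setminus\bigcup_{i\in\sigma(F)}T_i$$

as a bit array, and $E(F)=F\setminus\hat F$ as a list. An event with new set $T$ is handled as follows.

1. Use Lemma 7, with the library padded by empty sets, to find the blocks meeting $\hat F\cap T$ for each requested $F$.
2. If $F$ has at most $n/s^4$ such blocks, compute $F\cap T$ by scanning these blocks and $E(F)$. This is correct because $F\cap T\subseteq(\hat F\cap T)\cup E(F)$.
3. Otherwise compute $F\cap T$ directly in time $O(n)$. Call this request *wasteful* if $|F\cap T|\le3\theta$.
4. If the event has more than $n/s^9$ wasteful requests, append $T$ to the library. For each wasteful $F$, add the new index to $\sigma(F)$ and update $\hat F$ and $E(F)$ in time $O(n)$.

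Each addition to $\sigma(F)$ removes more than $n/s^4$ elements from $\hat F$. It adds at most $3\theta$ elements to $E(F)$. Hence

$$|\sigma(F)|\le s^4,\qquad |E(F)|\le3\theta s^4=3n/s^4 .$$

The signatures have total size at most $Ns^4=3ns^{12}$, and each library index occurs in more than $n/s^9$ of them. So the library never has more than $3s^{21}=R$ sets, as Step 1 requires.

Over all events, Step 1 costs $\tilde O((n^2s+N\sqrt n)\,n/s^2)=\tilde O(n^3/s)$. Step 2 costs $O(n/s^2)$ per request, hence $O(n^3/s)$ in total.

Steps 3 and 4 cost $O(n)$ for each request that reaches Step 3. At most $W$ of these requests are not wasteful. Events that extend the library have at most $Ns^4$ wasteful requests in total, since each such request enlarges a signature. The other events have at most $N\cdot n/s^9=3n^2/s$ wasteful requests in total. By (3), Steps 3 and 4 cost $O(n^3/s)$.

By Lemma 6, absorption takes total time $\tilde O(n^3/s)=n^3/2^{\Omega(\sqrt{\log n})}$. Lemma 4 now gives Theorem 1. ∎

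## 5. Proof of Theorem 2

### 5.1 Part (a)

Suppose OMv in dimension $q$ takes total time $O(q^{3-\varepsilon})$ and has error probability at most $1/3$. (Allowing polynomial preprocessing gives an equivalent hypothesis [HKNS15].) Decrease $\varepsilon$ by at most a constant factor so that $1/\varepsilon$ is an integer and $\varepsilon\le1/2$.

Run $O(\log n)$ independent copies of each OMv instance and take majorities. Our reduction is otherwise deterministic. For a fixed input, the queries of the error-free execution are therefore fixed, and a union bound shows that all of them are answered correctly with high probability. We assume this from now on.

Let $s$ be the largest power of two with $s\le n^{\varepsilon^2/1000}$, and put

$$g=s^{5/\varepsilon},\qquad t=gs^2,\qquad b=(ts^2)^{1/\varepsilon}.$$

Then $t\le s^{6/\varepsilon}$, so $t^3s\le s^{10/\varepsilon^2}\le n^{0.01}$ and (1) holds. Also $g\le b\le s^{7/\varepsilon^2}\le n^{0.007}$.

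**Tiled matrices.** A *$q$-tiled matrix* is a $k\times n$ Boolean matrix, initially zero, with one OMv instance for each $q\times q$ tile. An instance is restarted after $q$ queries and whenever its tile changes. We charge its whole running time $\tilde O(q^{3-\varepsilon})$ when it starts.

Overwriting a row then costs $\tilde O(nq^2)$. A *sweep* queries every tile once. For any $r\ge q$, initialization and up to $r$ sweeps cost

$$\tilde O(rkn/q^{\varepsilon}).\tag{4}$$

We keep three such matrices:

- the $n$ current snapshots, $g$-tiled;
- the at most $ns$ batches, $g$-tiled;
- the batches again, $b$-tiled.

All row overwrites together cost $\tilde O(Nnb^2)=O(n^3/s)$.

A sweep of a $g$-tiled matrix with the indicator vector of a set $T$ reveals, for each row $F$, the column blocks that meet $F\cap T$. Scanning those blocks produces $F\cap T$ in time $O(n/g+g|F\cap T|)$, and always in time $O(n)$. We call this *direct listing*. Since $g\theta=n/s^2$, these block scans cost $O(n^2s\cdot n/s^2+Wn)=O(n^3/s)$ over all listed candidates.

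The listing procedure has three cases.

**Case 1: a new batch.** Sweep the snapshot matrix and list all candidates directly. There are at most $ns$ such sweeps. By (4) they cost $\tilde O(ns\cdot n^2/s^5)=\tilde O(n^3/s)$.

**Case 2: a new snapshot with at least $n/s^2$ candidates.** Sweep the $g$-tiled batch matrix and list all candidates directly. Each pair is listed only once, so this case occurs at most $ns^3$ times. By (4) the sweeps cost $\tilde O(ns^3\cdot n^2s/s^5)=\tilde O(n^3/s)$.

**Case 3: a new snapshot $T$ of $u$ with fewer than $n/s^2$ candidates.** Consider the bipartite graph that joins each candidate batch $F$ to the elements of $F\cap T$. We compute a maximal matching in this graph with one sweep of the $b$-tiled matrix.

Visit the tiles in any order. Query each tile with the currently unmatched elements of $T$ among its columns. If some unmatched candidate row gets answer 1, scan the tile in time $O(b^2)$ and extend the matching greedily inside it. After its visit, a tile contains no edge between an unmatched candidate and an unmatched element. So the final matching is maximal.

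Every tile scan enlarges the matching, so tile scans cost $O(Nnb^2)$ in total. By (4), the at most $N$ sweeps cost $\tilde O(nt\cdot n^2s/(ts^2))=\tilde O(n^3/s)$.

Let $H$ be the set of matched elements, so that $|H|<n/s^2$. By maximality, every unmatched candidate $F$ satisfies $F\cap T\subseteq H$. We list each of these candidates by scanning $H$. Over all pairs this costs $O(n^2s\cdot n/s^2)=O(n^3/s)$. Matched candidates remain unlisted.

**Deferred scans.** These arise only from matched candidates in Case 3. Fix a snapshot $T$ of $u$, and consider the deferred scans for $u$ that start while $T$ is current. After the scan of $F$, the element matched to $F$ lies in $T\cap X_u$. Distinct batches are matched to distinct elements. So when the $j$-th such scan starts, (2) gives

$$j-1\le|T\cap X_u|<\theta .$$

Thus there are at most $N\theta=3n^2$ deferred scans overall. Each costs $O(n/s)$.

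By Lemmas 6 and 4, the total time is $\tilde O(n^3/s)=O(n^{3-\Omega(\varepsilon^2)})$. ∎

### 5.2 Part (b)

We use the layered graph of [KD23, §4.1] online. Suppose the grammar generates $r_1\cdots r_k$ with $k\ge2$. Take layers $V_0,\dots,V_k$, each a copy of $[n]$. Edges from $V_{i-1}$ to $V_i$ have label $r_i$.

For $1<i<k$, insert the identity matching from $V_{i-1}$ to $V_i$. Join $y\in V_{k-1}$ to $x\in V_k$ whenever $M_{xy}=1$. When the $j$-th vector $v$ arrives, join $j\in V_0$ to the support of $v$ in $V_1$.

Every walk from $V_0$ to $V_k$ spells $r_1\cdots r_k$. So the reported pairs $(j,x)$ with $x\in V_k$ give exactly the support of $Mv$. The graph has $O(n)$ vertices. ∎

## 6. Proof of Theorem 3

Give opening edges weight $+1$ and closing edges weight $-1$. Write $\operatorname{wt}(\pi)$ for the weight of a walk $\pi$.

A *configuration* is a pair $(v,h)$ of a vertex and an integer *height* $h\ge0$. A *run* follows edges and adds their weights to the height, which must stay nonnegative. Write $c\leadsto c'$ if there is a run from $c$ to $c'$. We must find all pairs with $(u,0)\leadsto(v,0)$.

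Raising all heights of a run by the same amount gives another run. Reversing all edges and negating their weights reverses all runs; we call the resulting graph the *reverse graph*.

### 6.1 Cells

Let $k$ be the least integer with $2^{k-1}\ge2n$. Level 0 consists of height 0. For $1\le i\le k$, level $i$ consists of the heights in $[L,2L)$, where $L=2^{i-1}$.

For a power of two $\lambda$, a *$\lambda$-pump* at a vertex $p$ is a closed walk from $p$ that has positive weight and all prefix weights in $[-2\lambda,2\lambda]$. Searching $V\times[-2\lambda,2\lambda]$ finds one, or shows that none exists, in time $O(m\lambda)$.

A *cell* of level $i\ge1$ is a set $\{p\}\times I$, where $I\subseteq[L,2L)$ is a dyadic interval, of one of two kinds:

- *pumpable*: $|I|<L$ and $p$ has an $|I|$-pump;
- *long*: $|I|=L$ and $i<k$.

The cells of level 0 are the singletons $\{(p,0)\}$, which we count as long.

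**Lemma 8.** Let $1\le i\le k$ and $L=2^{i-1}$. Suppose a run starts at height at most $L$ and reaches height $2L$. Then it meets at least $L/2$ distinct cells of level $i$ before it first reaches $2L$.

*Proof.* Stop the run when it first reaches $2L$. To each dyadic interval $[x,x+\lambda)\subseteq[L,2L)$ we assign a segment of the run that goes from height $x$ to height $x+\lambda$ and stays in $[x,x+\lambda]$.

The whole interval gets the segment that starts at the last visit to height $L$. Given the segment of an interval, its lower half gets the prefix ending at the first visit to the middle height. Its upper half gets the suffix starting at the last visit to the middle height.

Let $(p_h,h)$ be the first configuration of the segment of $[h,h+1)$. These configurations occur in order of $h$. If $h<h'$ lie in a dyadic interval $I\subseteq[L,2L)$ and $p_h=p_{h'}$, then the walk between the two configurations is an $(|I|/2)$-pump.

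For each $h$, let $\lambda_h$ be the least power of two below $L$ such that $p_h$ has a $\lambda_h$-pump. If there is none, let $\lambda_h=L$. Put $C_h=\{p_h\}\times I_h$, where $I_h$ is the dyadic interval of length $\lambda_h$ that contains $h$.

If $C_h=C_{h'}$ with $h\ne h'$, then $\lambda_h\ge2$ and $p_h$ has a $(\lambda_h/2)$-pump, contradicting the choice of $\lambda_h$. So the $L$ sets $C_h$ are distinct. For $i<k$ they are all cells. For $i=k$, at most $n\le L/2$ of them have $\lambda_h=L$, and the rest are cells. ∎

### 6.2 Searching from a cell

**Lemma 9.** After preprocessing in expected time $\tilde O(mn)$, the following holds. For any pumpable cell $\{p\}\times I$, in time $\tilde O(m|I|)$ we can build a table that decides $(p,h)\leadsto(v,h')$ in constant time, for every $h\in I$ and every configuration $(v,h')$.

*Proof.* **Preprocessing.** Start with $K=\emptyset$. While $G-K$ has a negative cycle, find one, and add to $K$ a vertex at which the cycle's prefix weight is smallest. Finding a negative cycle, or showing that there is none, takes expected time $\tilde O(m)$ by the Las Vegas algorithm of [BNW22]. There are at most $n+1$ rounds.

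Rotating its cycle shows that each $z\in K$ has a negative closed walk $C_z$ whose suffix weights are all nonpositive.

Let $G'$ be $G$ without the edges entering $K$. It has no negative cycle. So Bellman–Ford gives a potential $\varphi$ with $\varphi(v)\le\varphi(u)+\operatorname{wt}(e)$ for every edge $e=(u,v)$ of $G'$.

**A criterion.** Let $a\in[1,2|I|]$ be the weight of an $|I|$-pump at $p$. Since $2|I|\le L$, this pump can be run from every height at least $L$. Cover $I$ by consecutive intervals $[H,H+a)$ with $H\ge L$, of total length at most $3|I|$. We handle each interval in time $\tilde O(ma)$.

For walks from $p$, define $D(\text{empty walk})=H$ and $D(\pi e)=\max\{0,D(\pi)+\operatorname{wt}(e)\}$. By induction,

$$D(\pi)=\max\Big\{H+\operatorname{wt}(\pi),\ \max_{\sigma\text{ a suffix of }\pi}\operatorname{wt}(\sigma)\Big\},$$

where the empty suffix is included. For $r\in\mathbb Z_a$, let $\Delta(v,r)$ be the minimum of $D(\pi)$ over all walks from $p$ to $v$ of weight $r$ modulo $a$, or $\infty$ if there is none. We claim that for $h\in[H,H+a)$,

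$$(p,h)\leadsto(v,h')\iff\Delta\big(v,(h'-h)\bmod a\big)\le h'.\tag{5}$$

Suppose $\pi$ is such a run. Then $H+\operatorname{wt}(\pi)\le h'$. Every suffix has weight at most $h'$, because heights are nonnegative. So $D(\pi)\le h'$.

Conversely, let $\pi$ witness the right side, and put $h''=h'-\operatorname{wt}(\pi)$. The suffix bounds show that $\pi$ is a run from $(p,h'')$ to $(v,h')$. Moreover $h''\ge H$ and $h''\equiv h\pmod a$, so $h''=h+ja$ for some $j\ge0$. Run the pump $j$ times and then follow $\pi$. This proves (5).

**Computing $\Delta$.** Work in the product graph on $V\times\mathbb Z_a$, which tracks the weight modulo $a$. Traversing $C_z$ changes $D$ to $\max\{0,D+\operatorname{wt}(C_z)\}$. A sufficiently large multiple of $a$ traversals therefore makes $D$ zero and preserves the residue. Hence $\Delta(z,r)=0$ whenever $z\in K$ and $(z,r)$ is reachable from $(p,0)$. One graph search finds these nodes.

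Give these nodes label 0, and give $(p,0)$ label $H$ unless it already has label 0. Splitting each walk at its last visit to $K$ shows that it remains to propagate these labels along edges of $G'$.

Each edge map $D\mapsto\max\{0,D+\operatorname{wt}(e)\}$ is monotone. It also never decreases the key $D-\varphi(v)$. These two properties suffice for Dijkstra's algorithm (see [Knu77]), which computes $\Delta$ in time $\tilde O(ma)$. ∎

**Lemma 10.** Let $\{p\}\times I$ be a long cell of level $i$, and let $U=2^{i+1}$. For each $h\in I$, let $Q_h$ be a given set of *seeds*: configurations of height at most $U$ that are reachable from $(p,h)$. In time $O(m|I|+\sum_h|Q_h|)$ we can build sets $Q_h^*$, with constant-time membership tests, such that:

- every member of $Q_h^*$ is reachable from $(p,h)$;
- $Q_h^*$ contains every configuration reachable from $Q_h$ by a run whose heights are all at most $U$.

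*Proof.* Process the heights $h\in I$ in increasing order. At stage $h$, the allowed nodes are the pairs $(v,j)$ with $-h\le j\le U$, and $(v,j)$ represents the configuration $(v,h+j)$. Mark the nodes that represent $Q_h$. Then close the marked set under edges between allowed nodes.

Keep all marks from earlier stages. They remain valid, because $(p,h)\leadsto(v,h+j)$ implies $(p,h+1)\leadsto(v,h+1+j)$.

Let $Q_h^*$ be the set of configurations represented by marked nodes at the end of stage $h$. It has both properties. To test membership, store the stage at which each node was first marked.

There are $O(|I|)$ values of $j$, and each node is expanded once. Each later stage opens one new value of $j$, and inspecting the edges into its nodes costs $O(m)$. ∎

### 6.3 The algorithm

**Sampling.** At level 0 select all cells. At each level $i\ge1$, select each cell independently with probability $\min\{1,20\ln n/L\}$.

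To do so, sample among all sets $\{p\}\times I$ with $I$ dyadic, and test only the sampled sets for pumps. For each interval length, the expected total size of the sampled sets is $O(n\log n)$. So the tests take expected time $\tilde O(mn)$, and the selected cells have expected total size $\tilde O(n)$.

Let $\mathcal S_i$ be the union of the selected cells of level $i$. Independently, obtain sets $\mathcal T_i$ in the same way from the reverse graph.

Fix in advance one run for each reachable pair of configurations of height below $2^k$. There are $O(n^4)$ such pairs. A fixed run to which Lemma 8 applies at level $i$ misses all the selected cells promised by that lemma with probability at most $n^{-10}$. The same holds in the reverse graph. So with high probability:

> $(\ast)$ For every $i<k$, each fixed run that has both endpoints below height $2^i$ and reaches height $2^{i+1}$ visits $\mathcal S_{i+1}$ before its first visit to that height, and visits $\mathcal T_{i+1}$ after its last visit to that height.

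**Tables.** For $i=k,k-1,\dots,0$ we compute a table $\mathcal R_i$ of reachable pairs in $\mathcal S_i\times\mathcal T_i$. All cells of level $k$ are pumpable, so Lemma 9 gives $\mathcal R_k$ exactly. Given $\mathcal R_{i+1}$, we proceed in two steps.

1. Compute $\mathcal R'\subseteq\mathcal S_{i+1}\times\mathcal T_i$ by searching from each selected cell of $\mathcal S_{i+1}$. For a pumpable cell use Lemma 9. For a long cell use Lemma 10, where the seeds of a configuration $d$ are all $d'$ with $(d,d')\in\mathcal R_{i+1}$.
2. Compute $\mathcal R_i$ by searching in the reverse graph from each selected cell of $\mathcal T_i$. For a pumpable cell use Lemma 9. For a long cell use Lemma 10, where the seeds of a configuration $c'$ are $c'$ itself and all $d$ with $(d,c')\in\mathcal R'$.

Output $\mathcal R_0$. Note that $\mathcal S_0=\mathcal T_0=V\times\{0\}$.

**Correctness.** The tables contain only reachable pairs. Assume $(\ast)$, and assume inductively that $\mathcal R_{i+1}$ contains all reachable pairs of $\mathcal S_{i+1}\times\mathcal T_{i+1}$. Take $c\in\mathcal S_i$ and $c'\in\mathcal T_i$ with $c\leadsto c'$, and consider their fixed run.

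If this run stays below height $2^{i+1}$, Step 2 finds $(c,c')$, either by Lemma 9 or from the seed $c'$.

Otherwise $(\ast)$ splits the run as

$$c\leadsto d\leadsto d'\leadsto c',\qquad d\in\mathcal S_{i+1},\quad d'\in\mathcal T_{i+1},$$

where the first and last parts stay below height $2^{i+1}$. By induction $(d,d')\in\mathcal R_{i+1}$. So Step 1 finds $(d,c')$, and then Step 2 finds $(c,c')$. This completes the induction.

**Time.** Searching from a cell costs $\tilde O(m)$ per configuration in the cell, plus the number of seeds. The two samples are independent and each has expected total size $\tilde O(n)$. So the expected number of seeds and table entries, counted with multiplicity when cells overlap, is $\tilde O(n^2)$. The total expected time is $\tilde O(mn+n^2)=\tilde O(mn)$. ∎

## References

- **[AGHP92]** N. Alon, O. Goldreich, J. Håstad, R. Peralta. Simple constructions of almost $k$-wise independent random variables. *Random Structures & Algorithms*, 1992.
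- **[AHU68]** A. Aho, J. Hopcroft, J. Ullman. Time and tape complexity of pushdown automaton languages. *Information and Control*, 1968.
- **[AWY15]** A. Abboud, R. Williams, H. Yu. More applications of the polynomial method to algorithm design. SODA 2015.
- **[BGKL24]** K. Bringmann, A. Grønlund, M. Künnemann, K. G. Larsen. The NFA acceptance hypothesis: non-combinatorial and dynamic lower bounds. *TheoretiCS*, 2024. arXiv:2311.10204.
- **[BM26]** A. R. Balasubramanian, R. Majumdar. Pushdown reachability requires $N^2$ time on multitape Turing machines. arXiv:2611.27814.
- **[BNW22]** A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.
- **[Bra18]** P. Bradford. Efficient exact paths for Dyck and semi-Dyck labeled path reachability. arXiv:1802.05239.
- **[Cha08]** S. Chaudhuri. Subcubic algorithms for recursive state machines. POPL 2008.
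- **[CMS22]** D. Chistikov, R. Majumdar, P. Schepper. Subcubic certificates for CFL reachability. POPL 2022.
- **[Cop82]** D. Coppersmith. Rapid multiplication of rectangular matrices. *SIAM Journal on Computing*, 1982.
- **[CW16]** T. Chan, R. Williams. Deterministic APSP, orthogonal vectors, and more: quickly derandomizing Razborov–Smolensky. SODA 2016.
- **[HKNS15]** M. Henzinger, S. Krinninger, D. Nanongkai, T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
- **[KD23]** P. Koutris, S. Deep. The fine-grained complexity of CFL reachability. POPL 2023. Corrected version: arXiv:2308.09284.
- **[Knu77]** D. Knuth. A generalization of Dijkstra's algorithm. *Information Processing Letters*, 1977.
- **[Liu24]** Y. P. Liu. On approximate fully-dynamic matching and online matrix-vector multiplication. FOCS 2024.
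- **[LW17]** K. G. Larsen, R. Williams. Faster online matrix-vector multiplication. SODA 2017. arXiv:1605.01695.
- **[Maj26]** R. Majumdar. Beating Rytter's bound: all-pairs CFL reachability in $O(n^3(\log\log n)^2/(\log n)^2)$ time. 2026. As cited in [BM26].
- **[MP21]** A. Mathiasen, A. Pavlogiannis. The fine-grained and parallel complexity of Andersen's pointer analysis. POPL 2021.
- **[Ryt85]** W. Rytter. Fast recognition of pushdown automaton and context-free languages. *Information and Control*, 1985.
- **[UY91]** J. Ullman, M. Yannakakis. High-probability parallel transitive-closure algorithms. *SIAM Journal on Computing*, 1991.
- **[Wil14]** R. Williams. Faster all-pairs shortest paths via circuit complexity. STOC 2014. Full version: arXiv:1312.6680.
- **[Yan90]** M. Yannakakis. Graph-theoretic methods in database theory. PODS 1990.
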